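# L²-torsion and the minimal volume entropy of aspherical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $M$ be a closed aspherical manifold of dimension $n$ whose fundamental group is sofic, for example residually finite. For a Riemannian metric $g$, let $h(g)$ be the exponential growth rate of the volume of balls in the universal covering. Under a lower Ricci curvature bound, the $L^2$-Betti numbers of $M$ are known to be bounded by a multiple of the volume. We obtain the corresponding statement for the $L^2$-torsion $\rho^{(2)}(M)$, with no curvature assumption.

**Theorem.** *(i) If $M$ is $L^2$-acyclic, then $|\rho^{(2)}(M)|\le C_n\,h(g)^n\operatorname{vol}(M,g)$ for every $g$, where $C_n$ depends only on $n$.*

*(ii) If $\inf_g h(g)^n\operatorname{vol}(M,g)=0$, in particular if the minimal volume of $M$ is zero, then $M$ is $L^2$-acyclic and $\rho^{(2)}(M)=0$.*

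The proof rests on the positivity of a relative torsion attached to Poincaré duality. It also bounds $\rho^{(2)}(M)$ by the stable integral simplicial volume.

**Table of contents**

0. Introduction and statements of the results
1. Integral operators and their complexes
   - 1.1 Determinants and Gaussian sums
   - 1.2 Heights
   - 1.3 Complexes and relative torsion
2. Relative torsion of a fundamental cycle
   - 2.1 The complex spanned by a cycle
   - 2.2 Proof of Proposition 0.2
3. Fundamental cycles and volume entropy
   - 3.1 Colourings
   - 3.2 Proof of Proposition 0.3
4. Proof of Theorem 0.1 and Corollary 0.4

Appendix A. Gaussian sums

Appendix B. The hypotheses

## 0. Introduction and statements of the results

Let $M$ be a closed connected smooth manifold of dimension $n\ge1$, with fundamental group $\Gamma$ and universal covering $\tilde M$. A triangulation of $M$ gives a finite free $\mathbb Z\Gamma$-complex $(C_*(\tilde M),\partial)$. One calls $M$ *$L^2$-acyclic* if all its $L^2$-Betti numbers $b_k^{(2)}(M)$ vanish, and *of determinant class* if the Fuglede–Kadison determinants $\det\partial_k$ are nonzero. When both conditions hold, the $L^2$-torsion is

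$$\rho^{(2)}(M)=\sum_k(-1)^{k+1}\log\det\partial_k. \tag{0.1}$$

If $\Gamma$ is sofic, then $M$ is of determinant class and $\rho^{(2)}(M)$ is a homotopy invariant ([ES], [Lü]).

For a Riemannian metric $g$ put

$$h(g)=\lim_{r\to\infty}\frac1r\log\operatorname{vol}B_{\tilde M}(x,r),\qquad E(M)=\inf_g\,h(g)^n\operatorname{vol}(M,g).$$

Thus $E(M)^{1/n}$ is the minimal volume entropy. By Bishop's inequality, $E(M)$ is at most $(n-1)^n$ times the minimal volume.

Lück conjectured that an aspherical $M$ with vanishing simplicial volume is $L^2$-acyclic, of determinant class, and has $\rho^{(2)}(M)=0$ ([Lü], Conjecture 14.1). The part concerning Betti numbers goes back to Gromov. The main geometric conditions forcing the simplicial volume to vanish come from [Gr]: zero minimal volume, $E(M)=0$, or an amenable open cover of multiplicity at most $n$.

For $L^2$-Betti numbers of aspherical manifolds, Sauer [Sa1] treated minimal volume and amenable covers, and Braun and Sauer [BS] treated upper bounds on the volume of balls. Bounds for the growth of torsion homology in finite coverings are given in [Sa2] and [FLPS].

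For $\rho^{(2)}$, vanishing is known in the presence of a circle action [Lü], of an amenable fundamental group [LT], or of an infinite elementary amenable normal subgroup [We]. To our knowledge it was open, even for residually finite $\Gamma$, whether volume bounds $\rho^{(2)}(M)$ and whether zero minimal volume forces it to vanish. One cannot simply pass to the limit in the estimates for finite coverings, since determinants need not converge [Ka].

**Theorem 0.1.** *For every $n$ there is a constant $C_n$ such that the following holds for every closed aspherical $n$-manifold $M$ with sofic fundamental group.*

*(i) If $M$ is $L^2$-acyclic, then $|\rho^{(2)}(M)|\le C_nE(M)$.*

*(ii) If $E(M)=0$, then $M$ is $L^2$-acyclic and $\rho^{(2)}(M)=0$.*

The theorem follows from two inequalities involving the parametrized simplicial volume of Gromov and Schmidt [Sc]. Let $\alpha$ be a measure preserving action of $\Gamma$ on a standard probability space $(X,\mu)$. Put $\Lambda=L^\infty(X,\mathbb Z)$, and let $S_*$ be the singular chain complex of $\tilde M$.

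For oriented $M$, an *$\alpha$-fundamental cycle* is a cycle $z=\sum_j\varphi_j\otimes\sigma_j$ in the coinvariants $(\Lambda\otimes S_n)_\Gamma$ which is homologous to the image of an integral fundamental cycle. Define

$$|M|^\alpha=\inf\sum_j\int_X|\varphi_j|\,d\mu,$$

the infimum being taken over all such expressions. When $X$ is a point, this is the integral simplicial volume $\|M\|_{\mathbb Z}$.

Sofic actions are recalled in subsection 2.2. If $\Gamma$ is sofic, then its action on a point and its Bernoulli shifts are sofic ([EL], [Pa]).

**Proposition 0.2.** *Let $M$ be oriented, not necessarily aspherical.*

*(i) $\sum_kb_k^{(2)}(M)\le2^{n+1}|M|^\alpha$.*

*(ii) If $\alpha$ is sofic and $M$ is $L^2$-acyclic, then $|\rho^{(2)}(M)|\le2^{n+1}\log(2n+2)\,|M|^\alpha$.*

Part (i) is due to Gromov and Schmidt [Sc]. Part (ii) is the new assertion.

**Proposition 0.3.** *Let $M$ be oriented and aspherical, with arbitrary fundamental group. Let $\beta$ be the Bernoulli shift on $(0,\infty)^\Gamma$, each coordinate carrying the measure $e^{-t}dt$. Then $|M|^\beta\le B_nE(M)$, where $B_n$ depends only on $n$.*

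In particular $E(M)$ bounds the $L^2$-Betti numbers of every aspherical manifold.

**Corollary 0.4.** *Let $M$ be oriented, with sofic fundamental group.*

*(i) If $M$ is aspherical and $L^2$-acyclic, and $\operatorname{Ric}_g\ge-(n-1)g$, then $|\rho^{(2)}(M)|\le C_n(n-1)^n\operatorname{vol}(M,g)$.*

*(ii) Suppose $M$ is aspherical and has an open cover of multiplicity at most $n$ by sets whose fundamental groups have amenable image in $\Gamma$. Then $M$ is $L^2$-acyclic and $\rho^{(2)}(M)=0$.*

*(iii) If $M$ is $L^2$-acyclic, then*
$$|\rho^{(2)}(M)|\le2^{n+1}\log(2n+2)\,\inf_{M'\to M}\frac{\|M'\|_{\mathbb Z}}{\deg(M'\to M)},$$
*where $M'$ runs over the finite connected coverings of $M$.*

We do not prove Lück's conjecture under its original hypothesis of vanishing simplicial volume, and we do not remove the assumption of soficity.

The use of a mapping cone in (0.2) below is modelled on the relative torsion of Carey, Mathai and Mishchenko, as developed by Burghelea, Friedlander and Kappeler [BFK]. There two complexes, whose own torsions may be undefined, are compared through the torsion of the mapping cone of a chain map between them.

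Here the chain map $f:C\to D$ is given by Poincaré duality. Its source is the chain complex of $\tilde M$, and its target is spanned by the faces of a small fundamental cycle. The complex $D$ is small, but it need not be $L^2$-acyclic. The map $f$ has only a left homotopy inverse, and neither map has controlled norm. We attach to every complex numbers $t_k\ge0$ such that

$$t_k(D)=t_k(C)+t_k(\operatorname{Cone}f) \tag{0.2}$$

and such that, for $L^2$-acyclic $M$,

$$\rho^{(2)}(M)=\sum_k(-1)^{k+1}t_k(C). \tag{0.3}$$

The positivity of the last term of (0.2) then gives Proposition 0.2 (ii).

For a complex of free abelian groups, $t_k$ is the logarithm of the order of the torsion subgroup of $H_{k-1}$. That order equals $\det\partial_k$ divided by the covolumes of two lattices (cf. [BV], §2). We replace these covolumes by heights defined through Gaussian sums, which survive a sofic limit.

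Several other ideas are borrowed. Gaussian sums as invariants of lattices are treated in [Bo]. Counting approximate integral solutions to study determinants is the approach of [LT] and [Ha]. Chain retracts are used to bound torsion homology in [Sa2] and [LLMSU]. The proof of Proposition 0.3 combines Gromov's exponential smoothing [Gr] and Sauer's randomization [Sa1] with the exponential clocks of [BNS] and [MPX].

The paper has four sections and two appendices.

Section 1 constructs the numbers $t_k$ and proves (0.2) and (0.3) for abstract complexes.

Section 2 applies them to a fundamental cycle and proves Proposition 0.2.

Section 3 proves Proposition 0.3. It is independent of Sections 1 and 2.

Section 4 deduces Theorem 0.1 and Corollary 0.4.

Appendix A proves the required facts on Gaussian sums. Appendix B gives examples concerning the hypotheses.

## 1. Integral operators and their complexes

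### 1.1 Determinants and Gaussian sums

Fix nonempty finite sets $V_i$ and a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Let $\mathcal M$ be the tracial ultraproduct of the matrix algebras $M_{V_i}(\mathbb C)$. An *operator* is a rectangular matrix over $\mathcal M$. The trace on $m\times m$ operators is normalized by $\operatorname{Tr}1=m$.

An operator is *real*, respectively *integral*, if it is represented by a norm-bounded sequence of real, respectively integer, matrices. The real operators are the fixed points of entrywise conjugation, so spectral projections of real selfadjoint operators are real. All operators in this section are real. We use three further terms.

- A *form* is a positive invertible operator.
- A projection is *diagonal* if it is represented by diagonal matrices with entries $0,1$.
- An operator is *elementary* if it is a product of integral block triangular operators whose diagonal blocks are identities.

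Denote by $r(d)$ the range projection of $d$. Let $\nu$ be the spectral measure of $d^*d$ with respect to $\operatorname{Tr}$. The logarithm of the Fuglede–Kadison determinant is

$$L(d)=\tfrac12\int_{(0,\infty)}\log\lambda\,d\nu(\lambda)\in[-\infty,\infty).$$

If $p$ is a projection, $Q\ge0$, and $pQp$ is invertible on the range of $p$, put

$$L_p(Q)=\operatorname{Tr}\log(pQp+1-p).$$

We use the following standard properties (cf. [Lü], §3.2).

**(D1)** $L(d^*)=L(d)$ and $L(d\oplus d')=L(d)+L(d')$.

**(D2)** $L(Ud)=L(d)+\frac12L_{r(d)}(U^*U)$ for invertible $U$.

**(D3)** $\operatorname{Tr}\log Q=L_p(Q)-L_{1-p}(Q^{-1})\le L_p(Q)+L_{1-p}(Q)$ for every form $Q$.

Property (D3) follows from block elimination. Indeed, the Schur complement of $pQp$ is the inverse of $(1-p)Q^{-1}(1-p)$, and it is at most $(1-p)Q(1-p)$.

If $x=xp$ is bounded below on the range of $p$, then (D2) with $U=Q^{1/2}$ gives

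$$L_p(x^*Qx)=2L(x)+L_{r(x)}(Q). \tag{1.1}$$

By the Cauchy–Schwarz inequality, every form satisfies

$$Q\le(1+\eta)\,pQp+(1+\eta^{-1})(1-p)Q(1-p)\qquad(\eta>0). \tag{1.2}$$

An $m\times m$ form $Q$ is represented by real symmetric matrices $Q_i$ with $a\le Q_i\le b$ for some $a,b>0$. Define

$$\theta(Q)=\lim_\omega\frac1{|V_i|}\log\sum_{x\in\mathbb Z^{m|V_i|}}e^{-\pi\langle Q_ix,x\rangle}.$$

Put $\kappa(T)=\log\sum_{j\in\mathbb Z}e^{-\pi Tj^2}$. Then $\kappa(1)<1/10$, and $\kappa(T)\to0$ as $T\to\infty$.

**Lemma 1.1.** *The number $\theta(Q)$ is finite and independent of the representatives. It has the following properties.*

**(T1)** *$\theta(Q)\ge\theta(Q')\ge0$ if $Q\le Q'$, and $\theta(Q\oplus Q')=\theta(Q)+\theta(Q')$ for all forms $Q,Q'$.*

**(T2)** $\theta(Q)=\theta(Q^{-1})-\frac12\operatorname{Tr}\log Q$.

**(T3)** *$\theta(U^*QU)=\theta(Q)$ for elementary $U$.*

**(T4)** *$\theta(A+d^*Qd)\le\theta(Q)+\theta(A+Sd^*d)$ for forms $A,Q$, integral $d$ and $S>0$.*

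**(T5)** *$\theta(e+T(1-e))=\kappa(1)\operatorname{Tr}e+\kappa(T)\operatorname{Tr}(1-e)$ for a diagonal projection $e$ and $T>0$.*

The proof is in Appendix A.

### 1.2 Heights

**Definition 1.2.** The *height* of a projection $p$ is

$$H(p)=\sup_Qv_p(Q)\in(-\infty,\infty],\qquad v_p(Q)=-\theta(Q)-\tfrac12L_p(Q),$$

where $Q$ runs over all forms of the same size as $p$.

When each $V_i$ is a point and $p$ projects onto a rational subspace $W$, the height is the logarithm of the covolume of $W\cap\mathbb Z^m$ in $W$. This motivates the definition but is not used below.

**Lemma 1.3.**

*(i) $H(p)=H(1-p)$, and $H(0)=H(1)=0$.*

*(ii) $H(r(Up))=H(p)+\frac12L_p(U^*U)$ for elementary $U$.*

*(iii) $H(p\oplus p')=H(p)+H(p')$.*

*(iv) $H(p)\ge-\kappa(1)\operatorname{Tr}e$ if $e$ is a diagonal projection with $p\le e$.*

**Proof.** (i) By (T2) and (D3),

$$v_p(Q)=v_{1-p}(Q^{-1}). \tag{1.3}$$

This gives the first assertion. Moreover $H(0)=-\inf_Q\theta(Q)=0$ by (T1) and (T5).

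(ii) Apply (1.1) to $x=Up$, and note that $2L(Up)=L_p(U^*U)$. Together with (T3), this gives

$$v_{r(Up)}(Q)=v_p(U^*QU)+\tfrac12L_p(U^*U).$$

Now take the supremum over $Q$.

(iii) Consider forms $a\oplus b$ which are block diagonal with respect to $p$ and $1-p$. By (T1), $v_p(a\oplus b)$ increases with $b$. By (1.3) and (T1), it also increases as $a$ decreases.

Let $Q$ be any form, and let $Q'$ be the block diagonal form on the right of (1.2). Then

$$v_p(Q)\le v_p(Q')+\tfrac12\log(1+\eta)\operatorname{Tr}p.$$

Since $\eta$ is arbitrary, it follows that

$$H(p)=\lim_{T\to\infty}v_p\big(T^{-1}p+T(1-p)\big),$$

the limit being increasing. The expression under the limit is additive under direct sums.

(iv) For $Q=e+T(1-e)$ we have $L_p(Q)=0$. Use (T5) and let $T\to\infty$. ∎

The next inequality is the source of all positivity in the paper.

**Proposition 1.4.** *For every integral operator $d$,*

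$$H(r(d))+H(r(d^*))\le L(d).$$

*In particular, all three numbers are finite.*

**Proof.** Put $p=r(d)$, and let $q=1-r(d^*)$ be the projection onto the kernel. By Lemma 1.3 (i), it suffices to prove

$$\theta(Q_1)+\theta(Q_2)\ge-\tfrac12L_q(Q_1)-\tfrac12L_p(Q_2)-L(d) \tag{1.4}$$

for all forms $Q_1$ on the source and $Q_2$ on the target of $d$.

Let $\delta,\varepsilon,\eta>0$. Let $q_\delta$ be the spectral projection of $d^*d$ for $[0,\delta]$, and put

$$A=(1+\eta)\,q_\delta Q_1q_\delta+\varepsilon(1-q_\delta).$$

Since $d^*d\ge\delta(1-q_\delta)$, inequality (1.2) shows that $A+Sd^*d\ge Q_1$ for $S$ large. Using (T1), (T4), (T2) and (D3) in turn, we obtain

$$\begin{aligned}
\theta(Q_1)+\theta(Q_2)&\ge\theta(A+d^*Q_2d)\\
&\ge-\tfrac12\operatorname{Tr}\log(A+d^*Q_2d)\\
&\ge-\tfrac12L_{q_\delta}\big((1+\eta)Q_1+d^*Q_2d\big)-\tfrac12L_{1-q_\delta}(\varepsilon+d^*Q_2d).
\end{aligned}$$

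Let $\varepsilon\to0$. By (1.1), the last term tends to

$$-L\big(d(1-q_\delta)\big)-\tfrac12L_{p_\delta}(Q_2),\qquad p_\delta=r\big(d(1-q_\delta)\big).$$

Next let $\delta\to0$. Then $q_\delta\to q$ and $p_\delta\to p$ in the $2$-norm, and $\|q_\delta d^*Q_2dq_\delta\|\le\delta\|Q_2\|$. The function $\operatorname{Tr}\log$ is $2$-norm continuous on positive operators with spectrum in a fixed compact subset of $(0,\infty)$. Hence

$$L_{q_\delta}\big((1+\eta)Q_1+d^*Q_2d\big)\to L_q\big((1+\eta)Q_1\big),\qquad L_{p_\delta}(Q_2)\to L_p(Q_2).$$

Also $L(d(1-q_\delta))\to L(d)$ by monotone convergence. Letting $\eta\to0$ gives (1.4).

Finiteness follows because heights are greater than $-\infty$ and $L(d)<\infty$. ∎

**Definition 1.5.** The *torsion* of an integral operator $d$ is

$$t(d)=L(d)-H(r(d))-H(r(d^*)).$$

**Proposition 1.6.**

*(i) $t(d)=t(d^*)\ge0$, and $t(d\oplus d')=t(d)+t(d')$.*

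*(ii) $t(0)=t(\pm1)=0$.*

*(iii) $t(UdV)=t(d)$ for elementary $U,V$.*

*(iv) If $d=e'de$ for diagonal projections $e,e'$, then $t(d)\le L(d)+\kappa(1)(\operatorname{Tr}e+\operatorname{Tr}e')$.*

**Proof.** Statements (i), (ii) and (iv) follow from Proposition 1.4, (D1) and Lemma 1.3.

For (iii), replace $d$ by $Ud$. This leaves $r(d^*)$ unchanged. By (D2) and Lemma 1.3 (ii), it increases both $L(d)$ and $H(r(d))$ by $\frac12L_{r(d)}(U^*U)$. So $t(Ud)=t(d)$. Multiplication by $V$ is handled by taking adjoints. ∎

### 1.3 Complexes and relative torsion

An *integral complex* $C$ is a finite sequence of integral operators $\partial_k:C_k\to C_{k-1}$ between free modules of finite rank, with $\partial_k\partial_{k+1}=0$. Chain maps and homotopies are also required to be integral. Put

$$t_k(C)=t(\partial_k).$$

We call $C$ *weakly acyclic* if $r(\partial_{k+1})+r(\partial_k^*)=1$ for all $k$.

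**Proposition 1.7.** *If $C$ is weakly acyclic, then*

$$\sum_k(-1)^{k+1}L(\partial_k)=\sum_k(-1)^{k+1}t_k(C).$$

**Proof.** Put $p_k=r(\partial_{k+1})$. By Lemma 1.3 (i),

$$L(\partial_k)=t_k(C)+H(p_{k-1})+H(p_k).$$

The heights cancel in the alternating sum. ∎

The mapping cone of a chain map $f:C\to D$ is given by

$$(\operatorname{Cone}f)_k=D_k\oplus C_{k-1},\qquad\partial(x,c')=(\partial x+fc',-\partial c').$$

**Definition 1.8.** The *relative torsion* of $f$ in degree $k$ is $\mathcal R_k(f)=t_k(\operatorname{Cone}f)$.

It is finite and nonnegative, with no acyclicity assumption on $C$, $D$ or the cone.

**Proposition 1.9.** *If $f:C\to D$ has a left homotopy inverse, then*

$$\mathcal R_k(f)=t_k(D)-t_k(C).$$

*In particular $t_k(C)\le t_k(D)$.*

**Proof.** Let $g:D\to C$ be a chain map, and let $s$ satisfy $\partial s+s\partial=gf-1$. Consider the mapping cylinder

$$Z_k=C_k\oplus D_k\oplus C_{k-1},\qquad\partial(c,x,c')=(\partial c-c',\ \partial x+fc',\ -\partial c').$$

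We compute $t_k(Z)$ in two ways, each time after an elementary change of coordinates.

First replace $c$ by $\tilde c=c+gx+sc'$. The first component of the differential becomes

$$(\partial c-c')+g(\partial x+fc')-s\partial c'=\partial\tilde c.$$

So $Z$ becomes $C\oplus\operatorname{Cone}f$. By Proposition 1.6, $t_k(Z)=t_k(C)+\mathcal R_k(f)$.

Alternatively, replace $x$ by $\tilde x=x+fc$ and $c'$ by $\tilde c'=c'-\partial c$. The differential becomes

$$(c,\tilde x,\tilde c')\mapsto(-\tilde c',\ \partial\tilde x,\ 0).$$

Up to the order of the coordinates, this is the direct sum of the differential of $D$, of $-1$, and of a zero operator. Hence $t_k(Z)=t_k(D)$. ∎

No bound on $f$, $g$ or $s$ enters Proposition 1.9.

## 2. Relative torsion of a fundamental cycle

In this section $M$ is oriented. Let $R=\Lambda\rtimes\Gamma$ be the algebraic crossed product, with involution and trace

$$(\varphi\gamma)^*=\gamma^{-1}\varphi,\qquad\operatorname{tr}\Big(\sum_\gamma\varphi_\gamma\gamma\Big)=\int_X\varphi_1\,d\mu.$$

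We identify $R\otimes_{\mathbb Z\Gamma}S_*$ with $\Lambda\otimes S_*$, on which $\Gamma$ acts diagonally. Put $C=R\otimes_{\mathbb Z\Gamma}C_*(\tilde M)$.

The trace of $R$ extends that of $\mathbb Z\Gamma$, and spectral measures are determined by moments. Therefore $C$ has the same $L^2$-Betti numbers and determinants as $C_*(\tilde M)$.

### 2.1 The complex spanned by a cycle

Let $z=\sum_j\varphi_j\otimes\sigma_j$ be an $\alpha$-fundamental cycle. Put $A_j=\{\varphi_j\neq0\}$ and $|z|=\sum_j\int|\varphi_j|\,d\mu$. Since the $\varphi_j$ are integer valued, $\sum_j\mu(A_j)\le|z|$.

Let $D\subset\Lambda\otimes S_*$ be the $R$-submodule generated by the elements $1_{A_j}\otimes\sigma$, where $\sigma$ runs over the faces of $\sigma_j$ of all dimensions. It is a subcomplex.

Choose a representative $\tau$ of each $\Gamma$-orbit of simplices which contains such a face. Let $A_\tau$ be the union of the sets $\gamma^{-1}A_j$ for which $\gamma\tau$ is a face of $\sigma_j$. Then

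$$D_k=\bigoplus_{\dim\tau=k}R\,(1_{A_\tau}\otimes\tau)\cong\bigoplus_{\dim\tau=k}R\,1_{A_\tau}.$$

Thus $D_k$ is finitely generated and projective, of dimension $m_k=\sum_{\dim\tau=k}\mu(A_\tau)$. An $n$-simplex has fewer than $2^{n+1}$ faces, so

$$\sum_km_k\le2^{n+1}|z|. \tag{2.1}$$

**Lemma 2.1.** *There is an $R$-linear chain map $f:C\to D$ with a left homotopy inverse.*

**Proof.** This is the usual duality argument (cf. [Sc]). Let $S^k=\operatorname{Hom}_{\mathbb Z\Gamma}(S_k,R)$, made into a left $R$-module by $(au)(\sigma)=u(\sigma)a^*$. For $u\in S^k$ define

$$u\cap(\varphi\otimes\sigma)=u(\sigma')^*\varphi\otimes\sigma''\in R\otimes_{\mathbb Z\Gamma}S_*,$$

where $\sigma'$ is the front $k$-face of $\sigma$ and $\sigma''$ is the complementary back face.

This expression is $R$-linear in $u$. It is unchanged when $(\varphi,\sigma)$ is replaced by $(\gamma\varphi\gamma^{-1},\gamma\sigma)$, and it satisfies the usual boundary formula. Hence, with the standard signs, $\cap z$ is a chain map

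$$S^{n-*}\to R\otimes_{\mathbb Z\Gamma}S_*,$$

and homologous cycles give homotopic maps.

The complexes $S_*$ and $C_*(\tilde M)$ are homotopy equivalent over $\mathbb Z\Gamma$. Under this equivalence, the cap product with an integral fundamental cycle is induced from the Poincaré duality equivalence over $\mathbb Z\Gamma$. So $\cap z$ is a homotopy equivalence, and its source and target are both homotopy equivalent to $C$.

Finally, $\varphi_j=\varphi_j1_{A_j}$, so the image of $\cap z$ lies in $D$. Thus a homotopy equivalence $C\to C$ factors through $D$. ∎

**Lemma 2.2.** *For $k\ge1$, the differential of $D$ satisfies $L(\partial_k)\le m_k\log(k+1)$.*

**Proof.** The element $\partial(1_{A_\tau}\otimes\tau)$ is a sum of $k+1$ terms, each of $2$-norm $\mu(A_\tau)^{1/2}$. Hence $\operatorname{Tr}(\partial_k^*\partial_k)\le(k+1)^2m_k$. The spectral measure of $\partial_k^*\partial_k$ gives mass at most $m_k$ to $(0,\infty)$.

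Integrate over $(0,\infty)$ the inequality

$$\log\lambda\le\big(2\log(k+1)-1\big)+\frac{\lambda}{(k+1)^2}.$$

Since $2\log(k+1)-1>0$, we obtain $2L(\partial_k)\le2m_k\log(k+1)$. ∎

### 2.2 Proof of Proposition 0.2

(i) By Lemma 2.1, the reduced $L^2$-homology of $C$ is a direct summand of that of $D$. Hence $b_k^{(2)}(M)\le m_k$. Use (2.1) and take the infimum over $z$.

(ii) The action $\alpha$ is *sofic* if there is a trace preserving $*$-homomorphism from $R$ to some ultraproduct $\mathcal M$ as in subsection 1.1 with two properties [Pa]:

- elements of $\Gamma$ are sent to classes of permutation matrices;
- characteristic functions are sent to diagonal projections.

Functions in $\Lambda$ take finitely many values, so matrices over $R$ are sent to integral operators. Their spectral measures are preserved. (Maps of free left modules are matrices acting on the right. Taking adjoints converts them to the convention of Section 1 without changing $L$ or $t$.)

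Thus $C$ becomes an integral complex. It is weakly acyclic because $M$ is $L^2$-acyclic. By (0.1) and Proposition 1.7, formula (0.3) holds. Since $t_k\ge0$,

$$|\rho^{(2)}(M)|\le\sum_kt_k(C). \tag{2.2}$$

Add to $D$ the modules $R(1-1_{A_\tau})$, with zero differential. The result is a finite free complex $\hat D$ containing $D$ as a direct summand. The map $f:C\to\hat D$ still has a left homotopy inverse. The differential of $\hat D$ satisfies $\partial_k=e_{k-1}\partial_ke_k$, where $e_k$ is a diagonal projection of trace $m_k$.

Proposition 1.9, Proposition 1.6 (iv) and Lemma 2.2 now give, for $1\le k\le n$,

$$t_k(C)=t_k(\hat D)-\mathcal R_k(f)\le m_k\log(k+1)+\kappa(1)(m_k+m_{k-1}).$$

Sum over $k$ and use $2\kappa(1)<\log2$. By (2.1) and (2.2),

$$|\rho^{(2)}(M)|\le2^{n+1}\log(2n+2)\,|z|.$$

Take the infimum over $z$. ∎

## 3. Fundamental cycles and volume entropy

In this section $M$ is oriented and aspherical. In particular $\Gamma$ is torsion-free.

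### 3.1 Colourings

Fix a smooth triangulation of $M$, and let $\mathcal V$ be the vertex set of its lift to $\tilde M$. A *colouring* is an almost everywhere defined measurable map $c:X\times\mathcal V\to\Gamma$ such that

$$c(\gamma x,\gamma v)=\gamma\,c(x,v).$$

For an $n$-simplex $\sigma$ of $M$, choose a lift with vertices $v_0,\dots,v_n$. Put

$$P_c(\sigma)=\mu\{x:\ c(x,v_0),\dots,c(x,v_n)\text{ are pairwise distinct}\}.$$

This number does not depend on the lift.

**Lemma 3.1.** *Every colouring satisfies $|M|^\alpha\le(n+1)!\sum_\sigma P_c(\sigma)$.*

**Proof.** We may assume that each function $c(\cdot,v)$ takes finitely many values. Indeed, choose representatives $v$ of the finitely many orbits in $\mathcal V$. Replace $c(x,v)$ by $1$ whenever it lies outside a finite set $F\subset\Gamma$, and extend equivariantly. As $F$ exhausts $\Gamma$, the new numbers $P(\sigma)$ converge to the old ones.

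Let $\Delta$ be the simplicial complex whose simplices are all nonempty finite subsets of $\Gamma$. As $\Gamma$ is torsion-free, the barycentric subdivision of $\Delta$ is a free $\Gamma$-complex. As $\tilde M$ is contractible, there is an equivariant continuous map $\Delta\to\tilde M$.

Barycentric subdivision followed by this map is an equivariant chain map $\psi$ from the oriented chains of $\Delta$ to $S_*$. It sends an oriented $k$-simplex to a signed sum of $(k+1)!$ singular simplices.

Define $\Psi:C_*(\tilde M)\to\Lambda\otimes S_*$ by

$$\Psi[v_0,\dots,v_k](x)=\psi\,[c(x,v_0),\dots,c(x,v_k)].$$

The bracket on the right is zero when two entries coincide. Then $\Psi$ is an equivariant chain map lifting the inclusion $\mathbb Z\to\Lambda$.

Its source is free over $\mathbb Z\Gamma$, and its target is a resolution of $\Lambda$. So $\Psi$ is equivariantly homotopic to the standard map $C_*(\tilde M)\to S_*\to\Lambda\otimes S_*$. Passing to coinvariants, we see that $\Psi$ sends the simplicial fundamental cycle to an $\alpha$-fundamental cycle. The simplex $\sigma$ contributes at most $(n+1)!\,P_c(\sigma)$ to its norm. ∎

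### 3.2 Proof of Proposition 0.3

Fix a metric $g$, a point $o\in\tilde M$, and a number $\lambda>h(g)$. Denote by $\xi=(\xi_\gamma)$ a point of $X=(0,\infty)^\Gamma$. The action is $(\gamma\xi)_{\gamma'}=\xi_{\gamma^{-1}\gamma'}$. For $v\in\mathcal V$ put

$$T_\gamma(v)=\xi_\gamma\,e^{\lambda\operatorname{dist}(v,\gamma o)}.$$

For fixed $v$, these are independent exponential random variables with rates $w_\gamma(v)=e^{-\lambda\operatorname{dist}(v,\gamma o)}$. Since $\lambda>h(g)$, the sum $W(v)=\sum_\gamma w_\gamma(v)$ is finite.

Almost surely, therefore, the minimum of the $T_\gamma(v)$ is attained at a unique $\gamma$. Call this element $c(\xi,v)$. This defines a colouring.

**Lemma 3.2.** *If the vertices $v_0,\dots,v_n$ of a lift of $\sigma$ lie within distance $\delta$ of $v_0$, then*

$$P_c(\sigma)\le(e^{2\lambda\delta}-1)^n.$$

**Proof.** Put $\gamma_i=c(\xi,v_i)$, $m=T_{\gamma_0}(v_0)$ and $b=e^{2\lambda\delta}-1$. By the triangle inequality and the definition of $\gamma_i$,

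$$T_{\gamma_i}(v_0)\le e^{\lambda\delta}T_{\gamma_i}(v_i)\le e^{\lambda\delta}T_{\gamma_0}(v_i)\le e^{2\lambda\delta}m.$$

So if the $\gamma_i$ are distinct, at least $n$ elements $\gamma\ne\gamma_0$ satisfy $T_\gamma(v_0)-m\le bm$.

Condition on $\gamma_0$ and $m$. The variables $T_\gamma(v_0)-m$, for $\gamma\neq\gamma_0$, are then independent and exponential with rates $w_\gamma(v_0)$. The conditional probability of the event above is thus at most

$$\sum_{\substack{J\subset\Gamma\\ |J|=n}}\ \prod_{\gamma\in J}b\,m\,w_\gamma(v_0)\le\frac{\big(b\,m\,W(v_0)\big)^n}{n!}.$$

The variable $mW(v_0)$ is exponential of rate $1$, so its $n$-th moment is $n!$. Taking expectations proves the lemma. ∎

We use the following standard fact on triangulations (see [BDG]; cf. [Wh], Chapter IV). There is a constant $a_n$ such that every closed Riemannian $n$-manifold has, for all sufficiently small $\delta$, a triangulation whose simplices have diameter at most $\delta$ and which has at most $a_n\delta^{-n}\operatorname{vol}(M,g)$ simplices of dimension $n$.

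For these triangulations, Lemmas 3.1 and 3.2 give

$$|M|^\beta\le(n+1)!\,a_n\Big(\frac{e^{2\lambda\delta}-1}{\delta}\Big)^n\operatorname{vol}(M,g).$$

Let $\delta\to0$, then $\lambda\to h(g)$, and take the infimum over $g$. This proves the proposition with $B_n=2^n(n+1)!\,a_n$. ∎

## 4. Proof of Theorem 0.1 and Corollary 0.4

**Proof of Theorem 0.1.** Passing to a double covering multiplies $b_k^{(2)}$ and $\rho^{(2)}$ by $2$, and multiplies $E$ by at most $2$. Subgroups of sofic groups are sofic. We may therefore assume that $M$ is oriented.

The Bernoulli shift $\beta$ is sofic because $\Gamma$ is. The preceding sections give three statements.

**(A)** $|M|^\beta\le B_nE(M)$, by Proposition 0.3.

**(B)** $\sum_kb_k^{(2)}(M)\le2^{n+1}|M|^\beta$, by Proposition 0.2 (i).

**(C)** If $M$ is $L^2$-acyclic, then $|\rho^{(2)}(M)|\le2^{n+1}\log(2n+2)\,|M|^\beta$, by Proposition 0.2 (ii).

Statements (A) and (C) prove part (i), with $C_n=2^{n+1}\log(2n+2)B_n$. If $E(M)=0$, then (A) and (B) show that $M$ is $L^2$-acyclic, and part (i) gives $\rho^{(2)}(M)=0$. ∎

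**Proof of Corollary 0.4.** (i) Bishop's inequality gives $h(g)\le n-1$. Apply Theorem 0.1.

(ii) Löh, Moraschini and Sauer [LMS] prove that an oriented closed aspherical $n$-manifold with such a cover has $|M|^\alpha=0$ for every essentially free action $\alpha$. The shift $\beta$ is essentially free. Apply (B) and (C).

(iii) A finite covering $M'$ is $L^2$-acyclic, has sofic fundamental group, and satisfies

$$\rho^{(2)}(M')=\deg(M'\to M)\,\rho^{(2)}(M).$$

Apply Proposition 0.2 (ii) to $M'$ and the action on a point. ∎

## Appendix A. Gaussian sums

We prove Lemma 1.1. For a real positive definite $N\times N$ matrix $Q$, put

$$\Theta(Q)=\sum_{x\in\mathbb Z^N}e^{-\pi\langle Qx,x\rangle}.$$

Then $\Theta\ge1$, and $\Theta$ is decreasing in $Q$. Poisson summation gives

$$\log\Theta(Q)+\tfrac12\log\det Q=\log\Theta(Q^{-1}). \tag{A.1}$$

The right side is increasing in $Q$. Hence, for $0<a\le Q\le Q''$,

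$$0\le\log\Theta(Q)-\log\Theta(Q'')\le\tfrac12\log\frac{\det Q''}{\det Q}\le\frac{\operatorname{tr}(Q''-Q)}{2a}.$$

Given $Q,Q'\ge a$, compare both with $Q''=Q+(Q'-Q)_+$. This yields

$$|\log\Theta(Q)-\log\Theta(Q')|\le\frac{\|Q-Q'\|_1}{2a}, \tag{A.2}$$

where $\|\cdot\|_1$ is the trace norm.

Two representatives of the same form satisfy $\|Q_i-Q_i'\|_1/|V_i|\to0$ along $\omega$. By (A.2), $\theta$ is well defined. It is finite because $\log\Theta(Q)\le N\kappa(a)$ when $Q\ge a$.

For (T1), choose representatives which are ordered, respectively block diagonal. Property (T2) is the limit of (A.1). For (T3), an elementary operator is represented by matrices in $SL_N(\mathbb Z)$ which are bounded and have bounded inverses. Property (T5) follows by factoring the sum.

It remains to prove (T4). Let $K$ be a subgroup of $\mathbb Z^N$, let $x_0\in\mathbb R^N$, and let $A$ be positive definite. Then

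$$\sum_{x\in x_0+K}e^{-\pi\langle Ax,x\rangle}\le\sum_{x\in K}e^{-\pi\langle Ax,x\rangle}. \tag{A.3}$$

Indeed, the component of $x_0$ which is $A$-orthogonal to $K$ contributes a factor at most $1$. For $x_0$ in the span of $K$, the left side is a periodic function of $x_0$ with positive Fourier coefficients, so it is largest at $0$.

Now let $d$ be an integer matrix and $K=\ker d\cap\mathbb Z^N$. Group the terms of $\Theta(A+d^*Qd)$ according to the integer vector $dx$. By (A.3),

$$\Theta(A+d^*Qd)\le\Theta(Q)\sum_{x\in K}e^{-\pi\langle Ax,x\rangle}\le\Theta(Q)\,\Theta(A+Sd^*d).$$

Applying this to representatives and passing to the limit gives (T4). ∎

## Appendix B. The hypotheses

**1. The order of the bound.** Let $M$ be a closed hyperbolic manifold of odd dimension $n\ge3$. It is $L^2$-acyclic and has residually finite fundamental group. Its $L^2$-torsion is a nonzero multiple of its volume, with a factor depending only on $n$ [HS]. Also $E(M)\le(n-1)^n\operatorname{vol}(M)$. So in odd dimensions $n\ge3$, Theorem 0.1 (i) is attained up to a dimensional constant.

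**2. Asphericity.** Let $N$ be a closed oriented hyperbolic $3$-manifold and $M=N\times S^2$. Shrinking the sphere shows that $E(M)=0$. On the other hand $M$ is $L^2$-acyclic, and the product formula [Lü] gives

$$\rho^{(2)}(M)=2\rho^{(2)}(N)=-\frac{\operatorname{vol}(N)}{3\pi}.$$

So Theorem 0.1 fails without asphericity. Proposition 0.2 still applies and shows that $|M|^\alpha>0$ for every sofic action $\alpha$.

**3. Soficity.** This hypothesis is used only to represent $R$ by integral operators in subsection 2.2. Without a hypothesis of this kind, determinant class is not guaranteed, and (0.1) may not define a number. We do not know whether determinant class alone suffices for Theorem 0.1.
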